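# Lin's theorem for any number of matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one K-theory class is the complete obstruction to approximating any number of almost commuting self-adjoint matrices by commuting ones. Three or four almost commuting real symmetric matrices are always near commuting ones, with the optimal square-root rate. For three Hermitian matrices we determine the distance to the commuting triples up to a universal factor. We deduce the optimal bound for two unitaries, exponentially localized Wannier bases for non-periodic real insulators in dimensions up to three, and the optimal rate in Ogata's theorem on macroscopic observables.

## 1. Introduction

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. A *tuple* is a list $H=(H_1,\dots,H_d)$ of self-adjoint $n\times n$ matrices over $\mathbb F$. Put
$$\delta(H)=\max_{i,j}\|[H_i,H_j]\|,\qquad D(H)=\min_{H'}\max_j\|H_j-H_j'\|,$$
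where $H'$ runs over commuting tuples over $\mathbb F$. Norms are operator norms, and no constant depends on $n$.

### Known results

**Pairs.** Lin [Li] proved that $D$ is small when $\delta$ is small for two Hermitian contractions. Kachkovskiy and Safarov [KS] obtained $D\le C\delta^{1/2}$. Loring and Sørensen [LS] proved the qualitative theorem for real pairs.

**More matrices.** The statement fails for three Hermitian matrices [Da, Ch]; see [BLR] for real counterexamples. Loring [Lo1] and Hastings and Loring [HL] showed that, for triples approximately satisfying the equation of a sphere, the Bott index is the only obstruction. The best rate there is $\delta^{1/4}$ [He2, Theorem 2.3]. For two unitaries the winding number is the only obstruction [ELP, GL], and the best rate is $\delta^{2/15}$ [DHK]. Enders and Shulman [ES] determined the finite-dimensional compact spaces for which *every* complex approximate representation is near an exact one. All have dimension at most two.

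**Wannier bases.** Exponentially localized bases are known to exist in dimension one [NN] and for periodic time-reversal symmetric systems in dimensions up to three [Pa]. Bols [Bo] recently obtained them for non-periodic systems on $\mathbb Z^2$ with Chern number zero. Necessary conditions appear in [LT, MMP].

**Macroscopic observables.** Ogata [Og] proved that averages of one-site observables over $N$ sites are asymptotically near commuting matrices. Herrera [He1] obtained the rate $N^{-1/7}$ for sites of dimension two.

### New results

Define
$$\mu(H)=\inf_{V,H'}\max_j\|H_j'V-VH_j\|,$$
where $V:\mathbb F^n\to\mathbb F^{n'}$ is an isometry and $H'$ is a commuting tuple on $\mathbb F^{n'}$. Clearly $\mu\le D$. Lemma 5 shows that $\mu\le C_d\,\delta^{1/2}$.

Set $\kappa=2$ if $\mathbb F=\mathbb C$, and $\kappa=4$ if $\mathbb F=\mathbb R$. For $d=\kappa+1$, fix anticommuting Hermitian unitaries $\gamma_1,\dots,\gamma_d$ on $\mathbb C^\kappa$. The *spectral localizer* [Lo2] is
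$$L_x(H)=\sum_j\gamma_j\otimes(H_j-x_j),\qquad x\in\mathbb R^d.$$
Write its eigenvalues as $\lambda_1(x)\le\dots\le\lambda_{2m}(x)$, and measure how far their median is from zero:
$$\beta(H)=\sup_{x}\operatorname{dist}\big(0,[\lambda_m(x),\lambda_{m+1}(x)]\big).$$

**Theorem A.** *There is a universal constant $C$ with the following properties.*

1. *If $d\le\kappa$, then $\mu\le D\le C\mu$. In particular, any three or four real symmetric matrices are within $C\delta^{1/2}$ of commuting real symmetric matrices.*
2. *For three Hermitian matrices, or five real symmetric matrices,*
$$C^{-1}(\mu+\beta)\le D\le C(\mu+\beta).$$
*In particular, $D\le C(\delta^{1/2}+\beta)$.*

No relation among the matrices and no bound on their norms is assumed.

**Corollary B.** *A Hermitian triple with $\delta(H)\le\delta$, $\|\sum H_j^2-1\|\le\delta$ and Bott index zero is within $C\delta^{1/2}$ of a commuting triple whose squares sum to $1$. Unitary matrices $U_1,U_2$ with winding number zero are within $C\|[U_1,U_2]\|^{1/2}$ of commuting unitaries. Both exponents are optimal.*

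These results follow from a theorem valid for every $d$. In §2 we attach a class $o(P)$ to each projection $P$ in the Roe algebra of a union of copies of $\mathbb Z^d$. It is the class of $P$, modulo diagonal projections, in $K_0$ of an ideal that records the local density of states of $P$. In §4 we attach such a projection to each sequence of tuples with bounded $\mu$.

**Theorem C.** *For every $d$ and both fields, $P$ is equivalent to a diagonal projection if and only if $o(P)=0$. If $\mu(H^k)=O(\varepsilon_k)$, then $D(H^k)=O(\varepsilon_k)$ if and only if the class attached to $(H^k/\varepsilon_k)_k$ vanishes.*

An *exponential Wannier basis* of a projection $P$ on $\ell^2(\mathbb Z^d;E)$ is an orthonormal basis $(\psi_\alpha)$ of its range with $\|\psi_\alpha(x)\|\le Ce^{-c|x-x_\alpha|}$. Here $x_\alpha\in\mathbb Z^d$, and $C,c>0$ are independent of $\alpha$.

**Theorem D.** *Let $E$ be a separable Hilbert space over $\mathbb F$. Let $P$ be a projection on $\ell^2(\mathbb Z^d;E)$ with $\|P_{xy}\|\le Ce^{-c|x-y|}$ and $\sup_x\operatorname{tr}P_{xx}<\infty$. Then $P$ has an exponential Wannier basis if and only if $o(P)=0$. This always holds if $d<\kappa$. If $d=\kappa$, it holds if and only if $[P]=0$ in $K_0$ of the Roe algebra.*

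*In particular, if $d\le3$ and $v\in L^\infty(\mathbb R^d;\mathbb R)$, every bounded isolated part of the spectrum of $-\Delta+v$ has a real exponential Wannier basis.*

**Theorem E.** *Let $A_1,\dots,A_d$ be Hermitian contractions on $\mathbb C^q$, and let $\bar A_j=\frac1N\sum_{a=1}^NA_j^{(a)}$ on $(\mathbb C^q)^{\otimes N}$. Then $D(\bar A)\le C_dN^{-1/2}$, where $C_d$ depends only on $d$. The rate is optimal.*

Our constants come from arguments by contradiction and are not explicit. For $d>\kappa+1$ we give the complete obstruction, but no numerical formula like Theorem A(2).

The use of Roe algebras follows [EM, LT]. Theorem C is a form of weak cancellation in the sense of [BP]. Absorbing a small error into a large commuting summand is an idea from C\*-algebra classification (compare [GL]), and the use of Hall's theorem in coarse geometry follows [Wh].

## 2. Local projections and their density

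Let $\Lambda$ be countable and $Y=\Lambda\times\mathbb Z^d$. Each copy of $\mathbb Z^d$ is a *sheet*. It carries the sup metric $|x-y|$, and different sheets are infinitely far apart. Write $B(x,r)$ for closed balls, $A^r$ for the closed $r$-neighbourhood of $A$, and $w(A)=\sum_{x\in A}w(x)$.

Let $E$ be separable and infinite-dimensional over $\mathbb F$; finite-dimensional fibres are included by embedding. On $\ell^2(Y;E)$ we have position operators $X_j$ and translations $u_t$, $t\in\mathbb Z^d$. All operators below preserve the sheets. An operator $T$ has *propagation at most $r$* if $T_{xy}=0$ for $|x-y|>r$. It is *diagonal* if it has propagation zero.

The *Roe algebra* $\mathcal R$ is the norm closure of the bounded operators with finite propagation and finite-rank entries. For projections in $\mathcal R$, write $P\sim Q$ if $P=W^*W$ and $Q=WW^*$ for some $W\in\mathcal R$. Direct sums are formed using $E\oplus E\cong E$. Call $P$ *trivial* if it is equivalent to a diagonal projection. A diagonal projection $e\in\mathcal R$ has a rank function $\operatorname{rk}e:Y\to\mathbb Z_{\ge0}$.

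Call a bounded operator $T$ *Lipschitz* if every $[X_j,T]$ is bounded, and *exponentially local* if $\|T_{xy}\|\le Ce^{-c|x-y|}$. The second property implies the first. The Fejér means
$$(F_lT)_{xy}=\prod_j\big(1-|x_j-y_j|/l\big)_+\,T_{xy}$$
are averages of $e^{it\cdot X}Te^{-it\cdot X}$. Hence $F_lT\to T$ in norm if $T\in\mathcal R$ or $T$ is Lipschitz. In particular, Lipschitz operators with compact entries lie in $\mathcal R$.

**Lemma 1.** *If $P\sim Q$ are both Lipschitz, or both exponentially local, then the equivalence is implemented by a partial isometry with the same property.*

*Proof.* Approximate an implementing $W$ by $W_0\in\mathcal R$ of finite propagation. Then $T=QW_0P$ is invertible from $\operatorname{ran}P$ to $\operatorname{ran}Q$, and $S=P-T^*T$ has norm less than $1$. So $T(1-S)^{-1/2}$ implements the equivalence. Expand $(1-S)^{-1/2}$ in a power series. In the Lipschitz case use $\|[X_j,S^k]\|\le k\|S\|^{k-1}\|[X_j,S]\|$. In the exponential case, the Schur test gives $\|e^{bX_j}Se^{-bX_j}\|<1$ for small real $b$. The conjugated series therefore converges, which gives exponential decay. ∎

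A *density class* is a translation-invariant subgroup $M\subset\mathbb Z^Y$ such that $f\in M$ and $|g|\le|f|$ imply $g\in M$. Note that $\mathbb Z^Y/M$ is torsion-free. The class generated by $w\ge0$ is
$$\langle w\rangle=\{f:\ \text{for some }C,\ |f(x)|\le C\,w(B(x,C))\text{ for all }x\}.$$

Let $J_M$ be the closure of the bounded diagonal operators whose rank function lies in $M$. Let $I_M$ be the closed span of the sets $J_Mu_t$. It is an ideal of $\mathcal R=I_{\mathbb Z^Y}$. The natural surjection $J_M\rtimes\mathbb Z^d\to I_M$ intertwines the faithful canonical expectation with $F_1$, so
$$I_M\cong J_M\rtimes\mathbb Z^d.$$
The diagonal projections in $I_M$ are exactly those with rank function in $M$. They form an approximate unit for both $J_M$ and $I_M$.

Define
$$\mathcal O(M)=\operatorname{coker}\big(K_0(J_M)\to K_0(I_M)\big),$$
using real K-theory when $\mathbb F=\mathbb R$. Write $[P]_M$ for the class of a projection $P\in I_M$. Because of the approximate unit, $K_0(I_M)$ is the Grothendieck group of the projections in $I_M$, and each of these is a summand of a diagonal one. So every element of $\mathcal O(M)$ has the form $[P]_M$, and
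$$[P]_M=0\iff P\oplus a\sim b\ \text{ for some diagonal projections }a,b\in I_M.\tag{1}$$

**Lemma 2.** *For each projection $P\in\mathcal R$ there is a smallest density class $M_P$ with $P\in I_{M_P}$. It has the following properties.*

*(a) Let $e$ be diagonal with entries $e_x=1_{(\tau,1]}(P_{xx})$. For small $\tau>0$ we have $\|(1-e)P\|\le\frac12$ and $M_P=\langle\operatorname{rk}e\rangle$.*

*(b) $P\sim P_1\oplus g$, where $g$ is diagonal and $\langle\operatorname{rk}g\rangle=M_P$.*

*Proof.* Since $\sum_yP_{xy}P_{yx}=P_{xx}$, we have $\|(1-e_x)P_{xy}\|\le\sqrt\tau$. Thus
$$\|(1-e)P\|\le\|P-F_lP\|+(2l)^d\sqrt\tau .$$
This is at most $\frac12$ if we take $l$ large and then $\tau$ small. Fix such a $\tau$ and put $w=\operatorname{rk}e$. Since $PeP\ge\frac34P$, we have $P\in I_{\langle w\rangle}$.

Now choose a new $l$ with $\|P-F_lP\|\le\tau/2$. Colour $Y$ by the $l^d$ cosets of $l\mathbb Z^d$, and process the colours in turn. In each round, delete every point $x$ of the current colour for which some remaining $y\ne x$ has $|x-y|<l$ and $w(y)\ge w(x)$. Such a $y$ has another colour, so it survives that round.

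Let $S$ be the final set. Its points are at mutual distance at least $l$. Following the deletions, each $x$ has a point $y\in S$ with $|x-y|\le l^{d+1}$ and $w(y)\ge w(x)$. So $g=e1_S$ satisfies $\langle\operatorname{rk}g\rangle=\langle w\rangle$.

The operator $g(F_lP)g$ is diagonal and at least $\tau g$. Hence $gPg\ge\tau g/2$, and $Pg(gPg)^{-1/2}$ makes $g$ equivalent to a subprojection of $P$. Finally, $P\in I_M$ implies $g\in I_M$, and hence $\langle w\rangle\subset M$. ∎

**Definition.** The *obstruction* of $P$ is $o(P)=[P]_{M_P}\in\mathcal O(M_P)$. It depends only on the equivalence class of $P$.

## 3. Cancellation

We now remove the stabilizing projection $a$ from (1). The part of $a$ away from a system of thin walls can be removed by finite-dimensional linear algebra. The part on the walls is small enough to fit inside the summand $g$ of $P$.

The *$r$-components* of a subset of $Y$ are the classes of the equivalence relation on it generated by $|x-y|\le r$.

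**Lemma 3.** *Let $u,v\ge0$ with $u\in\langle v\rangle$, and let $r\ge1$ be an integer. There are $Z\subset Y$ and $R$ such that the $r$-components of $Y\setminus Z$ have diameter at most $R$, and $u(A\cap Z)\le v(A^R)$ for every finite $A$.*

*Proof.* There is $C_1$ with $u(A)\le C_1v(A^{C_1})$ for all finite $A$. Take an integer $m\ge5^dC_1$ and put $l=mr$. For each $z\in\Lambda\times l\mathbb Z^d$, consider the disjoint shells
$$\{x:\ l+(i-1)r<|x-z|\le l+ir\},\qquad1\le i\le m.$$
One of them, $Z_z$, has $u(Z_z)\le u(B(z,2l))/m$. Let $Z=\bigcup_zZ_z$.

Every point lies in some $B(z,l)$. A chain starting there, with steps at most $r$ and avoiding $Z_z$, stays in $B(z,2l)$. So the components have diameter at most $4l$. Each point lies in at most $5^d$ of the balls $B(z,2l)$. Summing over the balls that meet $A$ gives
$$u(A\cap Z)\le\frac{5^d}{m}\,u(A^{4l})\le v(A^{4l+C_1}).\qquad∎$$

**Theorem 4.** *A projection $P\in\mathcal R$ is trivial if and only if $o(P)=0$.*

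*Proof.* A diagonal projection equivalent to $P$ lies in $I_{M_P}$, which proves necessity.

Suppose $o(P)=0$. Write $P\sim P_1\oplus g$ as in Lemma 2. Absorbing $g$ into the stabilizer in (1), we get $P_1\oplus a\sim b$, where $a,b$ are diagonal and $\operatorname{rk}a\in\langle\operatorname{rk}g\rangle$. So there is $W\in\mathcal R$ with
$$W^*W=a,\qquad WW^*\le b,\qquad b-WW^*\sim P_1.$$
Choose $W_0=bW_0a$ of propagation at most $r$ with $\|W-W_0\|\le\frac14$. Apply Lemma 3 to $u=\operatorname{rk}a$, $v=\operatorname{rk}g$ and $2r$. Split $a$ into $a'=a1_Z$ and $a''=a-a'$.

*Removing $a''$.* The $2r$-components $\Omega$ of $Y\setminus Z$ have disjoint neighbourhoods $\Omega^r$. Therefore the range projection $p$ of $W_0a''$ is a direct sum of projections $p_\Omega\le b1_{\Omega^r}$. Hence $b-p$ is a direct sum of finite-rank projections supported on disjoint sets of uniformly bounded diameter. Mapping the range of each block isometrically into the fibre over one point of its set shows that $b-p\sim b'$ for a diagonal $b'$.

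Each unit vector in the range of one of $Wa''$ and $W_0a''$ is within $\frac13$ of the range of the other. Thus $\|p-Wa''W^*\|<1$, and
$$b'\sim b-p\sim b-Wa''W^*\sim P_1\oplus a'.$$

*Absorbing $a'$.* Choose orthonormal bases of the fibres of $a'$ and of $g$. Join a basis vector of $a'$ to one of $g$ when their sites are within $R$. This bipartite graph is locally finite, and the inequality in Lemma 3 is Hall's condition. A matching of all the vectors of $a'$ gives a partial isometry of finite propagation. So $g\sim a'\oplus g'$ with $g'$ diagonal. Therefore
$$P\sim P_1\oplus a'\oplus g'\sim b'\oplus g'.\qquad∎$$

## 4. From matrices to projections

The next construction is a sequence of soft measurements, as in [Ha].

**Lemma 5.** $\mu(H)\le C_d\,\delta(H)^{1/2}$.

*Proof.* By scaling, assume $\delta(H)=1$. Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(t-k)^2=1$. The map $V_j\xi=(\chi(H_j-k)\xi)_{k\in\mathbb Z}$ is an isometry that adds a $j$-th lattice coordinate, and $\|X_jV_j-V_jH_j\|\le1$. Poisson summation gives
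$$\sum_ke^{ik\theta}\chi(t-k)=\sum_{m\in\mathbb Z}\hat\chi(\theta+2\pi m)\,e^{i(\theta+2\pi m)t}.$$
Substitute $t=H_j$. Since $\|[H_i,e^{isH_j}]\|\le|s|$, the commutator of the result with $H_i$ is bounded uniformly in $\theta$. Parseval's identity gives $\|H_iV_j-V_jH_i\|\le C$. Hence $V=V_d\cdots V_1$ satisfies $\|X_jV-VH_j\|\le1+Cd$. Its range is supported on finitely many sites. ∎

A *family* is a collection $H=(H^k)_{k\in\Lambda}$ of $d$-tuples with $\sup_k\mu(H^k)<\infty$. In the definition of $\mu$, round the joint eigenvalues of $H'$ to $\mathbb Z^d$. This gives an isometry $V=\bigoplus_kV^k$ into $\ell^2(Y;E)$, with $V^k$ supported on finitely many sites of sheet $k$, such that
$$\|X_jV-VH_j\|\le C.\tag{2}$$
We call $P=VV^*$ the projection of the family. If $V'$ is another choice, then $V'V^*$ is Lipschitz. So $P$ is well defined up to equivalence.

Call a projection in $\mathcal R$ *tame* if it is Lipschitz and is supported on finitely many sites of each sheet. By (2), the projection of a family is tame. Conversely, a tame $P$ is the projection of the family $H_P=(PX_jP|_{\operatorname{ran}P})_j$.

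For $x$ on sheet $k$, let $n_H(x,r)$ be the number of eigenvalues of $\sum_j(H_j^k-x_j)^2$ in $[0,r^2]$. Let $M_{\rm fin}$ be the density class of functions with finite support on each sheet.

**Proposition 6.** *Let $P$ be the projection of a family $H$.*

*(a) $\sup_kD(H^k)<\infty$ if and only if $P$ is trivial.*

*(b) $M_P$ is generated by the functions $n_H(\cdot,r)$, $r>0$. In particular, $M_P\subset M_{\rm fin}$.*

*Proof.* (a) If $D$ is bounded, we can choose $V$ with $VV^*$ diagonal. Conversely, let $P$ be trivial. By Lemma 1 there is a Lipschitz $W$ with $W^*W=P$ and $WW^*$ diagonal. Put $U=WV$. The operators $U^*X_jU$ commute, and $X_jU-UH_j$ is bounded. So $U^*X_jU-H_j$ is bounded.

(b) Take $e$ and $\tau$ from Lemma 2. For $\xi\in\operatorname{ran}e_x$, (2) gives
$$\|(H_j-x_j)V^*\xi\|\le C\|\xi\|\le C\tau^{-1/2}\|V^*\xi\|.$$
By min–max, $\operatorname{rk}e\le n_H(\cdot,C\sqrt{d/\tau})$.

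Conversely, let $\xi$ be a unit vector in the spectral subspace counted by $n_H(x,r)$. Then $\|(X_j-x_j)V\xi\|\le r+C$. With $R=4\sqrt d\,(r+C)$, the part of $V\xi$ outside $B(x,R)$ has norm at most $\frac14$. Also $\|(1-e)V\xi\|\le\frac12$. So $e1_{B(x,R)}V$ is injective on that subspace, and $n_H(x,r)\le(\operatorname{rk}e)(B(x,R))$. ∎

Theorem 4 and Proposition 6(a) prove **Theorem C**.

## 5. The obstruction group

We use two standard natural exact sequences. The first is the Pimsner–Voiculescu sequence ([PV]; see [Sc] for the real case). For an automorphism $\alpha$ of a C\*-algebra $B$, it gives
$$0\to K_i(B)/(1-\alpha_*)K_i(B)\to K_i(B\rtimes_\alpha\mathbb Z)\to K_{i-1}(B)^{\alpha_*}\to0.\tag{3}$$
The second relates a real C\*-algebra $B$ to its complexification [Sc]:
$$\cdots\to K_{i-1}(B)\xrightarrow{\eta}K_i(B)\to K_i(B_{\mathbb C})\to K_{i-2}(B)\xrightarrow{\eta}K_{i-1}(B)\to\cdots,\qquad2\eta=0.\tag{4}$$

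**Lemma 7.** *Naturally, $K_0(J_M)\cong K_{-\kappa}(J_M)\cong M$. Also $K_{-i}(J_M)=0$ for $0<i<\kappa$ and for $i=\kappa+1$.*

*Proof.* The algebra $J_M$ is a direct limit of products $\prod_x\mathrm{Mat}_{w(x)}(\mathbb F)$ with $0\le w\in M$. Projections over such a product are classified by their rank functions, so $K_0(J_M)=M$. In the complex case the products are von Neumann algebras, so $K_1=0$, and Bott periodicity finishes the proof.

In the real case, complexification is an isomorphism on $K_0$, and the odd complex groups vanish. Then (4) gives successively $K_{-1}=0$, $K_{-2}=0$, $K_{-3}=0$, and $K_{-4}\cong K_{-2}((J_M)_{\mathbb C})\cong M$. Finally, $\eta$ embeds $K_{-5}$ in the torsion-free group $K_{-4}$, so $K_{-5}=0$. ∎

Let $\nabla_jf(x)=f(x)-f(x-\mathbf e_j)$, where $\mathbf e_j$ is the $j$-th unit vector. For $M\subset M_{\rm fin}$ put
$$\hat M=\{\nu\in M_{\rm fin}:\ \nabla_j\nu\in M\text{ for all }j\}.$$

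**Proposition 8.**

*(a) If $d<\kappa$, then $\mathcal O(M)=0$.*

*(b) If $d=\kappa$, then $\mathcal O(M)\cong M^{\mathbb Z^d}$, the group of translation-invariant elements.*

*(c) If $d=\kappa+1$ and $M\subset M_{\rm fin}$, there is an isomorphism $\theta:\mathcal O(M)\to\hat M/M$.*

*(d) If $\mathbb F=\mathbb C$ and each $\nabla_j$ is injective on $M/\sum_{i<j}\nabla_iM$, then $\mathcal O(M)=0$.*

*Proof.* Let $B$ have commuting automorphisms, and suppose $K_{-i}(B)=0$ for $0<i<\kappa$. Put $B_j=B\rtimes\mathbb Z^j$. For $j<\kappa$, induction with (3) shows that:

- $K_0(B)\to K_0(B_j)$ is onto;
- $K_{-i}(B_j)=0$ for $0<i<\kappa-j$;
- $K_{j-\kappa}(B_j)\cong K_{-\kappa}(B)^{\mathbb Z^j}$.

One more application gives
$$\operatorname{coker}\big(K_0(B)\to K_0(B_\kappa)\big)\cong K_{-\kappa}(B)^{\mathbb Z^\kappa}.\tag{5}$$
Taking $B=J_M$ proves (a) and (b).

For (c), take $B=J_M\rtimes\mathbb Z$, using the first coordinate. The map $\nabla_1$ is injective on $M_{\rm fin}$. By (3) and Lemma 7, $K_{-i}(B)=0$ for $0<i<\kappa$, the map $K_0(J_M)\to K_0(B)$ is onto, and $K_{-\kappa}(B)=M/\nabla_1M$. So (5) gives $\mathcal O(M)\cong(M/\nabla_1M)^{\mathbb Z^{d-1}}$.

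The map $\nu\mapsto\nabla_1\nu$ embeds $\hat M/M$ in this group. To see that it is onto, let $f\in M$ satisfy $\nabla_jf=\nabla_1f_j$ with $f_j\in M$ for $j\ge2$. On each sheet, the sum of $f$ over the first coordinate is constant and finitely supported, so it is zero. Hence $f=\nabla_1\nu$ with $\nu\in M_{\rm fin}$. Injectivity of $\nabla_1$ gives $\nabla_j\nu=f_j$, so $\nu\in\hat M$.

For (d), induction with (3) gives $K_1(J_M\rtimes\mathbb Z^j)=0$ and identifies $K_0(J_M\rtimes\mathbb Z^j)$ with the quotient $M/\sum_{i\le j}\nabla_iM$ of $K_0(J_M)$. ∎

The isomorphisms above are natural for inclusions of density classes. They are also natural for the following *stacking maps*. For each $k\in\Lambda$, choose a finite list of pairs $(k_i,t_i)\in\Lambda'\times\mathbb Z^d$. For a function $f$ on $\Lambda'\times\mathbb Z^d$, put
$$(\Phi f)(k,x)=\sum_if(k_i,x+t_i).$$
For an operator $T$, let $\Phi T$ be the corresponding direct sum of translated sheets of $T$. If $\Phi M'\subset M$, then $\Phi$ is an equivariant $*$-homomorphism $J_{M'}\to J_M$ that acts on rank functions by the same formula. Naturality of (3) and (4) gives
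$$\theta[\Phi P]_M=\Phi\,\theta[P]_{M'}.\tag{6}$$

**Proof of Theorem A(1).** If the upper bound fails, rescaling gives tuples with $\mu(H^k)\le1$ and $D(H^k)\to\infty$. Their class $M_P\subset M_{\rm fin}$ contains no nonzero invariant function. So $\mathcal O(M_P)=0$ by Proposition 8(a,b), contradicting Theorem C. ∎

**Proof of Theorem D.** Suppose $o(P)=0$. By Theorem 4 and Lemma 1, an exponentially local partial isometry carries a diagonal projection onto $P$. Apply it to orthonormal bases of the fibres to get an exponential Wannier basis.

Conversely, take such a basis. There is $R$ such that each $\psi_\alpha$ has half its mass in $B(x_\alpha,R)$. So at most $2\sum_{y\in B(x,R)}\operatorname{tr}P_{yy}$ basis vectors have centre $x$, which is a uniform bound. The partial isometry sending orthonormal vectors at the sites $x_\alpha$ to the $\psi_\alpha$ is therefore exponentially local, with finite-rank entries. Hence $P$ is trivial.

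The case $d<\kappa$ is Proposition 8(a). For $d=\kappa$, part (b) shows that $\mathcal O(M_P)\to\mathcal O(\mathbb Z^Y)$ is injective. Since $\nabla_1$ is onto on $\mathbb Z^Y$, diagonal classes vanish in $K_0(\mathcal R)$. So $\mathcal O(\mathbb Z^Y)=K_0(\mathcal R)$.

For $h=-\Delta+v$, take $E=L^2([0,1)^d;\mathbb R)$. Exponential locality of $P$ is the Combes–Thomas estimate [CT]. The trace bound follows from $P\le Ce^{-h}$ and the boundedness of the heat kernel. ∎

## 6. The localizer detects the obstruction

In this section $d=\kappa+1$, and all density classes lie in $M_{\rm fin}$. For a family $H$ and $x$ on sheet $k$, let $s_H(x)$ be the signature of $L_x(H^k)$, that is, the number of positive minus the number of negative eigenvalues. Let $\ell_H(x,r)$ be the number of its eigenvalues in $[-r,r]$.

**Lemma 9.** *Let $P$ be the projection of $H$.*

*(a) The functions $\ell_H(\cdot,r)$ generate $M_P$.*

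*(b) If $H'$ is at bounded distance from $H$, then $s_H-s_{H'}\in M_P$.*

*(c) If $\sup_k\beta(H^k)<\infty$, then $s_H\in M_P$.*

*Proof.* We have $L_x(X)^2=1\otimes\sum_j(X_j-x_j)^2$. By (2), the quantities $\|L_x(H)\xi\|$ and $\big(\sum_j\|(1\otimes(H_j-x_j))\xi\|^2\big)^{1/2}$ differ by at most $C\|\xi\|$. Min–max and Proposition 6(b) give (a).

Weyl's inequality gives $|s_H-s_{H'}|\le2\ell_H(\cdot,C)$, which proves (b).

For (c), suppose $\beta\le r$ and $s_H(x)>0$. The number $m_-$ of negative eigenvalues is then less than $m$, and $s_H(x)\le2(m-m_-)$. The eigenvalues $\lambda_{m_-+1},\dots,\lambda_m$ lie in $[0,r]$. So $s_H(x)\le2\ell_H(x,r)$. Negative signatures are treated in the same way. ∎

For tame $P$ write $s_P=s_{H_P}$. This function is additive under direct sums, commutes with stacking, and vanishes for diagonal $P$. If $P\sim P'$ are tame projections in $I_M$, Lemmas 1 and 9(b) give $s_P-s_{P'}\in M$.

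Every projection in $I_M$ is equivalent to a tame one. Indeed, approximate it by a self-adjoint element of $I_M$ with finite propagation and finite support on each sheet. The spectral projection of this element above $\frac12$ is Lipschitz, by the Cauchy integral formula. We therefore have a homomorphism
$$\iota:\mathcal O(M)\to\mathbb Z^Y/M,\qquad\iota[P]_M=s_P+M.$$

**Proposition 10.** *There is an integer $c\ne0$, independent of $\Lambda$ and $M$, such that $\iota=c\,\theta$.*

*Proof.* Since $\theta$ is injective, tame projections $P,P'\in I_M$ satisfy
$$\theta[P]_M=\theta[P']_M\ \Longrightarrow\ s_P-s_{P'}\in M.\tag{7}$$

*Step 1: a universal example.* Index the sheets by the finite sets $S\subset\mathbb Z^d$. Put
$$\nu_0(S,x)=1_S(x),\qquad w_0=\sum_j|\nabla_j\nu_0|,\qquad M_0=\langle w_0\rangle.$$
Let $\partial S$ be the support of $w_0(S,\cdot)$. Then $M_0$ consists of the bounded functions that vanish whenever $\operatorname{dist}(x,\partial S)$ exceeds some constant. Choose a tame $Q\in I_{M_0}$ with $\theta[Q]_{M_0}=\nu_0+M_0$. We show that
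$$s_Q-c\,\nu_0\in M_0\quad\text{for some }c\in\mathbb Z.\tag{8}$$

The class of all bounded functions in $M_{\rm fin}$ contains both $M_0$ and $\nu_0$. Applying (7) in this class with $P'=0$ shows that $s_Q$ is bounded.

Next, we claim that there is $R$ such that $s_Q(S,x)$ depends only on $1_S(x)$ when $\operatorname{dist}(x,\partial S)\ge R$. Otherwise, for each $k\in\mathbb N$ there are points $(S_k,x_k)$ and $(S_k',x_k')$, at distance at least $k$ from the respective boundaries, where $\nu_0$ agrees and $s_Q$ differs. Define stacking maps
$$\Phi f(k,x)=f(S_k,x+x_k),\qquad\Phi'f(k,x)=f(S'_k,x+x'_k).$$
Let $M$ consist of those $f\in M_{\rm fin}$ such that, for each $x$, $f(k,x)=0$ for all large $k$. This density class contains $\Phi M_0$, $\Phi'M_0$ and $\Phi\nu_0-\Phi'\nu_0$. By (6) and (7), $\Phi s_Q-\Phi's_Q\in M$. Evaluating at $x=0$ gives a contradiction.

Since $Q$ vanishes on the sheet $S=\emptyset$, the value of $s_Q$ far outside $S$ is zero. Let $c$ be its value far inside. This proves (8).

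*Step 2: general classes.* Let $0\le\nu\in\hat M$. On sheet $k$, stack the sheets indexed by the level sets $\{x:\nu(k,x)\ge i\}$, for $1\le i\le\max\nu(k,\cdot)$. Then
$$\Phi\nu_0=\nu,\qquad\Phi w_0=\sum_j|\nabla_j\nu|\in M.$$
So $\Phi M_0\subset M$. By (6) and (8), $\theta[\Phi Q]_M=\nu+M$ and $\iota[\Phi Q]_M=c\nu+M$. The positive and negative parts of any element of $\hat M$ lie in $\hat M$. So these classes generate $\mathcal O(M)$, and $\iota=c\theta$.

*Step 3: $c\ne0$.* We use the standard fuzzy spheres. On $\operatorname{Sym}^N\mathbb C^\kappa$, let $H_j^N=N^{-1/2}\sum_{a=1}^N\gamma_j^{(a)}$. Then $\delta(H^N)\le2$. Let $\mathsf f$ be the flip on $\mathbb C^\kappa\otimes\mathbb C^\kappa$. On $\mathbb C^\kappa\otimes\operatorname{Sym}^N$, the operator $\sum_a\mathsf f_{0a}$ equals $N$ on $\operatorname{Sym}^{N+1}$ and $-1$ on its orthogonal complement.

For $d=3$ we have $\sum_j\gamma_j\otimes\gamma_j=2\mathsf f-1$. So $\sqrt N L_0(H^N)$ has eigenvalues $N$ and $-N-2$, and signature $2$.

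For $d=5$ we have $\sum_j\gamma_j\otimes\gamma_j=2\mathsf f-1+8\Pi$, where $\Pi$ projects onto an antisymmetric, maximally entangled vector. Let $T:\mathbb C^4\otimes\operatorname{Sym}^N\to\operatorname{Sym}^{N-1}$ be contraction with that vector. It vanishes on $\operatorname{Sym}^{N+1}$, and $\sum_a\Pi_{0a}=NT^*T$. In terms of boson annihilation operators $b_i$, we have $NTT^*=\frac14\sum_{i=1}^4b_ib_i^*=\frac{N+3}4$. So $\sqrt NL_0(H^N)$ equals $N$ on $\operatorname{Sym}^{N+1}$, equals $N+4$ on a copy of $\operatorname{Sym}^{N-1}$, and equals $-N-2$ on the rest. Its signature is
$$2\tbinom{N+4}3+2\tbinom{N+2}3-4\tbinom{N+3}3=2(N+2).$$
Now regard $H^N$ as a real tuple, with complexification $H^N\oplus\overline{H^N}$. Since $\gamma_1\cdots\gamma_5=\pm1$ is real, $(\bar\gamma_j)$ is unitarily equivalent to $(\gamma_j)$. So all multiplicities simply double.

In both cases $s_H(N,0)\ne0$, and $L_0(H^N)$ has no spectrum in $(-\sqrt N,\sqrt N)$. By Lemma 9(a), each element of $M_P$ vanishes at $(N,0)$ for large $N$. Thus $s_H\notin M_P$, and $\iota\neq0$ by Lemma 9(b). ∎

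**Proof of Theorem A(2).** The localizer of a commuting tuple has symmetric spectrum. Weyl's inequality therefore gives $\beta\le dD$. Together with $\mu\le D$, this is the lower bound.

If the upper bound fails, rescaling gives a family with $\mu+\beta\le1$ and $D(H^k)\to\infty$. Let $P$ be its projection. By Lemma 9(b,c), $\iota(o(P))=0$. Since $\mathbb Z^Y/M_P$ is torsion-free, Proposition 10 gives $\theta(o(P))=0$. So $o(P)=0$, contradicting Theorem C. ∎

The examples in Step 3 have $\delta\le2$ and $\beta\ge\sqrt N$. So the range of $d$ in Theorem A(1) is sharp.

## 7. The sphere and the torus

**Proof of Corollary B.** Write $\delta=\|[U_1,U_2]\|$ in the unitary case. We may assume that $\delta$ is small. For the sphere, put $p(y)=\sum y_j^2-1$. For unitaries, define Hermitian matrices by
$$H_1+iH_2=(2+\operatorname{Re}U_2)U_1,\qquad H_3=\operatorname{Im}U_2,$$
and put $p(y)=(\sum y_j^2+3)^2-16(y_1^2+y_2^2)$. In both cases $\Sigma=\{p=0\}$ is a connected compact surface on which $\nabla p\ne0$. Moreover $\|H_j\|\le C$, $\delta(H)\le C\delta$ and $\|p(H)\|\le C\delta$, for any ordering of the monomials.

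We have $L_x^2=1\otimes\sum_j(H_j-x_j)^2+O(\delta)$. If $L_x$ is singular, some unit vector $\xi$ therefore has $\|(H_j-x_j)\xi\|\le C\sqrt\delta$ for all $j$. Then $|x|\le C$ and $|p(x)|\le C\sqrt\delta$, so $x$ is within $C\sqrt\delta$ of $\Sigma$. The complement of this neighbourhood has two components. The signature is constant on each and vanishes on the unbounded one.

It also vanishes on the bounded one. For the sphere, this is the hypothesis on the Bott index. For the torus, we use the qualitative theorem of [ELP, GL]: unitaries with winding number zero are within $o(1)$ of commuting unitaries as $\delta\to0$, uniformly in $n$. For commuting unitaries, $L_{(2,0,0)}$ has signature zero and no spectrum in $(-1,1)$. So the signature at $(2,0,0)$ vanishes for our pair too.

The Lipschitz function $x\mapsto\operatorname{dist}(0,[\lambda_m(x),\lambda_{m+1}(x)])$ thus vanishes outside the neighbourhood. Hence $\beta\le C\sqrt\delta$. Theorem A(2) gives a commuting $H'$ within $C\sqrt\delta$ of $H$.

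Put $G=\sum H_j'^2$. For the sphere, use the triple $G^{-1/2}H'_j$. For the torus, the commuting normal matrices
$$4(G+3)^{-1}(H_1'+iH_2'),\qquad\tfrac14(G-5)+iH_3'$$
are within $C\sqrt\delta$ of $U_1$ and $U_2$. Take their unitary parts.

For optimality, fix noncommuting Hermitian $A,B$. Consider $(\varepsilon A,\varepsilon B,1)$ and $(e^{i\varepsilon A},e^{i\varepsilon B})$, which have $\delta=O(\varepsilon^2)$ and index zero. Commuting approximants within $o(\varepsilon)$ would force $[A,B]=0$. ∎

This answers two questions of Hastings and Loring [HL, §5.2]. They study gapped lattice Hamiltonians on a sphere of radius $L$, with natural length $\ell=v_{LR}/\Delta E$. They show that the compressed position operators, divided by $L$, satisfy the sphere relations with $\delta=C(\ell/L)^2$. They ask whether a vanishing index gives Wannier functions localized to length $\ell$, and whether it gives exponential localization.

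Take $\ell$ as the unit of length and round the sites to $\mathbb Z^3$. The Combes–Thomas estimate makes the Fermi projections exponentially local, with universal constants. By Corollary B, the compressed position operators have $D\le C$. By Proposition 6(a) and Lemma 1, every sequence of such systems has exponential Wannier bases with common constants. The constants are therefore universal, and both answers are yes.

## 8. Macroscopic observables

Call a collection of functions $\phi^k:\mathbb R^d\to[0,\infty)\cup\{-\infty\}$, $k\in\Lambda$, *peaked* if two conditions hold:

- Each is concave and upper semicontinuous, and is finite exactly on a nonempty compact set.
- There is $l$, independent of $k$, such that $\phi(\frac{x+y}2)\ge\frac{\phi(x)+\phi(y)}2+1$ whenever $|x-y|\ge l$.

The functions $\phi_r(x)=\max_{|y-x|\le r}\phi(y)$ are then peaked with constant $l+2r$. The functions $\phi'(x')=\max_t\phi(t,x')$ are peaked on $\mathbb R^{d-1}$. Define the density class
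$$M(\phi)=\{f:\ |f|\le Ce^{\phi_r}\text{ for some }C,r\}\subset M_{\rm fin}.$$

**Lemma 11.** *If $\phi$ is peaked and $\mathbb F=\mathbb C$, then $\mathcal O(M(\phi))=0$.*

*Proof.* By induction and Proposition 8(d), it suffices to prove that
$$0\to M(\phi)\xrightarrow{\nabla_1}M(\phi)\xrightarrow{\Sigma}M(\phi')\to0$$
is exact, where $\Sigma$ sums over the first coordinate. Injectivity of $\nabla_1$ is clear.

Let $|f|\le Ce^{\phi_r}$, and consider $\psi(t)=\phi_r(t,x')$ on a line where $f$ is not identically zero. Let $t_0$ maximize $\psi$. For $t\ge t_0$, the function $\psi$ is nonincreasing, and the midpoint inequality gives $\psi(t+l+2r)\le\psi(t)-2$. Hence
$$\sum_{i\ge0}e^{\psi(t+i)}\le C'e^{\psi(t)}\qquad(t\ge t_0),$$
and symmetrically for $t\le t_0$. The constant is uniform over all lines and sheets. Thus $\Sigma f\in M(\phi')$.

If $\Sigma f=0$, put $\nu(t,x')=\sum_{i\le t}f(i,x')=-\sum_{i>t}f(i,x')$. Use the first expression for $t\le t_0$ and the second for $t\ge t_0$. This gives $\nu\in M(\phi)$, and $\nabla_1\nu=f$.

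Finally, let $|g|\le Ce^{\phi'_r}$. On each line, place the value $g(x')$ at an integer nearest to a maximizer of $\phi_r(\cdot,x')$. This gives a preimage of $g$ bounded by $Ce^{\phi_{r+1}}$. ∎

**Proof of Theorem E.** Take any sequence of data $(q,N,A_1,\dots,A_d)$, and put $H_j=\sqrt N\bar A_j$. Then $\delta(H)\le2$, so these tuples form a family, with projection $P$. We must show that $D$ is bounded along it. Let $\mathsf S$ be the von Neumann entropy, and set
$$\phi(y)=\max\{N\mathsf S(\rho):\ \rho\text{ a state on }\mathbb C^q,\ \sqrt N\operatorname{tr}\rho A_j=y_j\text{ for all }j\},$$
with $\max\emptyset=-\infty$. Pinsker's inequality gives
$$\mathsf S\big(\tfrac{\rho+\sigma}2\big)\ge\tfrac12\big(\mathsf S(\rho)+\mathsf S(\sigma)\big)+\tfrac18\|\rho-\sigma\|_1^2.$$
So $\phi$ is peaked with $l=3$. By Theorem C and Lemma 11, it suffices to prove $M_P=M(\phi)$. By Proposition 6(b), this follows from the two bounds
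$$n_H(x,r)\le e^{\phi_r(x)},\qquad n_H(y,\sqrt{20d})\ge\tfrac12e^{\phi(y)}\qquad(x,y\in\mathbb R^d).\tag{9}$$

For the first bound, let $\omega$ be the maximally mixed state on the spectral subspace counted by $n_H(x,r)$, assumed nonzero. Let $\rho$ be the average of its one-site marginals. The point with coordinates $\operatorname{tr}\omega H_j=\sqrt N\operatorname{tr}\rho A_j$ is within $r$ of $x$. Subadditivity and concavity of entropy give
$$\log n_H(x,r)=\mathsf S(\omega)\le N\mathsf S(\rho)\le\phi_r(x).$$

For the second bound, assume $\phi(y)$ is finite and attained at $\rho$. Put $G_j=H_j-y_j$ and $Z(b)=\operatorname{tr}e^{b\cdot G}$ for $b\in\mathbb R^d$. The Gibbs variational principle, tested on $\rho^{\otimes N}$, gives $Z(b)\ge e^{\phi(y)}$ for all $b$. So
$$\log Z(b)+2\sqrt d\,|b|_2$$
attains its minimum at some $b$, where $|\cdot|_2$ is the Euclidean norm. Let $\omega=e^{b\cdot G}/Z(b)$ and $m_j=\operatorname{tr}\omega G_j$. Minimality gives $|m|_2\le2\sqrt d$ and $b\cdot m=-2\sqrt d\,|b|_2$.

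The state $\omega$ is a product state. So each $G_j$ has variance at most $1$, and $b\cdot G$ has variance at most $d|b|_2^2$. By Chebyshev's inequality, the spectral subspace $\{b\cdot G>0\}$ has $\omega$-probability at most $\frac14$. On its complement, $\omega\le1/Z(b)$.

Also $\operatorname{tr}(\omega\sum G_j^2)\le5d$. By Markov's inequality, the spectral projection $\Pi$ of $\sum G_j^2$ for $[0,20d]$ satisfies
$$\tfrac34\le\operatorname{tr}\omega\Pi\le\frac{\operatorname{rank}\Pi}{Z(b)}+\tfrac14 .$$
This proves (9), and hence the bound $D(\bar A)\le C_dN^{-1/2}$.

For optimality, let $A_1,A_2$ be the first two Pauli matrices, and let $\xi$ be the state with all spins up. Then $\|H_1\xi\|=\|H_2\xi\|=1$ and $|\operatorname{Im}\langle H_1\xi,H_2\xi\rangle|=1$. This imaginary part vanishes for a commuting Hermitian pair. So $2D(H)+D(H)^2\ge1$, that is, $D(\bar A)\ge(\sqrt2-1)N^{-1/2}$. ∎
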